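# Counterexamples to the Erdős–Simonovits and Foucaud–Krivelevich–Perarnau conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a connected bipartite graph $F_1$ with $\mathrm{ex}(n,F_1)=\Theta(n^{3/2})$ for which $\mathrm{ex}(n,F_1)/n^{3/2}$ does not converge. This disproves the conjecture of Erdős and Simonovits that bipartite Turán numbers are asymptotic to $cn^\alpha$. We also construct a connected bipartite graph $F_2$ with $\mathrm{ex}(G_{n,p},F_2)\sim\frac12pn^{3/2}$ for all $p\ge n^{-1/5000}$. This disproves, by a polynomial factor, the Foucaud–Krivelevich–Perarnau conjecture on relative Turán numbers and the McKinley–Spiro conjecture on random Turán numbers.

## 1. Introduction

Let $\mathrm{ex}(H,F)$ be the largest number of edges in an $F$-free subgraph of $H$, and let $\mathrm{ex}(n,F)=\mathrm{ex}(K_n,F)$. We consider three conjectures for bipartite graphs $F$ containing a cycle.

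**Conjecture A** (Erdős–Simonovits [6]; see [8]). *There are $c>0$ and $\alpha$ such that $\mathrm{ex}(n,F)\sim cn^\alpha$.*

This is the first part of Erdős Problem 713, reported as open in [1]. The converse assertion, that every rational $\alpha\in[1,2]$ is a Turán exponent, was proved recently [1, 4]. The hypergraph analogue of Conjecture A fails, by Ruzsa and Szemerédi [19]. For graphs we know of no earlier counterexample, even for finite families.

**Conjecture B** (Foucaud–Krivelevich–Perarnau [7], in the form of [20, Conjecture 1.1]). *If $H$ has maximum degree $\Delta$, then*
$$\mathrm{ex}(H,F)=\Omega\big(\mathrm{ex}(\Delta,F)/\Delta^2\big)\,e(H).$$

This says that cliques are the worst hosts. The original version asks, in every $\Delta$-regular $H$, for a spanning $F$-free subgraph of minimum degree $\Omega(\mathrm{ex}(\Delta,F)/\Delta)$. Perarnau and Reed [18] proved it whenever forbidding $F$ also forbids its locally injective homomorphic images, for example for $F=K_{s,t}$. Spiro and Verstraëte [20] showed that the analogue for $r$-uniform hypergraphs fails when $r\ge3$, and left the graph case open.

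**Conjecture C** (McKinley–Spiro [15]). *If $\mathrm{ex}(n,F)=\Theta(n^\alpha)$ and $p\ge n^{-1/m_2(F)}$, where $m_2$ is the 2-density, then with high probability*
$$\mathrm{ex}(G_{n,p},F)=\max\{\Theta(p^{\alpha-1}n^\alpha),\ n^{2-1/m_2(F)}(\log n)^{O(1)}\}.$$

This is known for $C_4$, $C_6$, $C_{10}$, for $K_{s,t}$ with $t$ large, and for theta graphs with many paths; see [15, 16].

We disprove all three conjectures.

**Theorem 1.** *There is a connected bipartite graph $F_1$ such that*
$$0<\liminf_{n\to\infty}\frac{\mathrm{ex}(n,F_1)}{n^{3/2}}<\limsup_{n\to\infty}\frac{\mathrm{ex}(n,F_1)}{n^{3/2}}=\frac12 .$$
*The ratio tends to $1/2$ along a sequence $n\to\infty$ if and only if the distance from $\log_4 n$ to the nearest integer tends to $0$.*

**Theorem 2.** *There is a connected bipartite graph $F_2$ with the following properties.*

1. *$\mathrm{ex}(n,F_2)=(\frac12+o(1))n^{3/2}$.*
2. *If $p\ge n^{-1/5000}$, then with high probability $\mathrm{ex}(G_{n,p},F_2)=(\frac12+o(1))pn^{3/2}$.*
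3. *For infinitely many $\Delta$ there is a $\Delta$-regular graph $H$ with $\mathrm{ex}(H,F_2)\le\Delta^{-1/2-1/10000}e(H)$.*

The weaker form of Conjecture A, that $\mathrm{ex}(n,F)=\Theta(n^\alpha)$ for some $\alpha$, is not settled here.

**Method.** We find a graph $D$ with Turán exponent strictly below $3/2$ in which some edges are redundant in projective planes, because incidence theorems imply them from the other edges. One of these theorems holds over every field, and another needs characteristic two. Using them, we modify $D$ so that a copy in the plane would force a 4-cycle. For Theorem 1 we then show that a nearly extremal graph resembles a plane, and we recover from it a group of exponent two and order $(1+o(1))\sqrt n$.

Several ingredients are borrowed. Lemma 4 adapts Janzer's Cauchy–Schwarz method [10], in the weighted form used in [11, 13]. Adding two hub vertices goes back to [6]. Section 5 is a container argument based on a sampling identity as in [9]. Lemma 12 is a self-correction argument in the spirit of [2]. The characteristic of a finite geometry was also exploited in the recent counterexample to the compactness conjecture [17].

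**Conventions.** Fix
$$k=10^6,\qquad\delta=10^{-5},\qquad\gamma=1/2000 .$$
Asymptotic statements refer to sequences with $n\to\infty$, and "whp" means with probability $1-o(1)$. A *$j$-path* is a sequence of $j+1$ distinct vertices in which consecutive vertices are adjacent. The *codegree* of two vertices is their number of common neighbours.

We use three standard facts.

* Every bipartite $F$ has $\mathrm{ex}(n,F)=O(n^{2-c})$ for some $c>0$, and $\mathrm{ex}(n,C_4)\le(\frac12+o(1))n^{3/2}$; see [8].
* For a prime power $q$, the polarity graph $ER_q$ has the points of $PG(2,q)$ as vertices, with distinct orthogonal points adjacent. It is $C_4$-free, has $q^2+q+1$ vertices, and has degrees $q$ and $q+1$ [3, 5].
* **Regularisation.** If $0<a<1$ and $\mathrm{ex}(n,F)$ is not $O(n^{1+a})$, then for some $K$ and infinitely many $n$ there is an $F$-free $n$-vertex graph with all degrees in $[2n^a,Kn^a]$. This is the Erdős–Simonovits regularisation lemma [6, 12] followed by random deletion of edges.

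## 2. The graphs

A *rung* is a 2-path $(z,c,z')$, and $c$ is its *centre*. Rungs $(z,c,z')$ and $(w,d,w')$ are *linked* if $zw$ and $z'w'$ are edges. We use two kinds: *$S$-rungs*, written $(x,s,x')$, and *$T$-rungs*, written $(y,t,y')$. In the following definitions, all vertices are distinct unless explicitly identified.

* A *step* is an $S$-rung linked to a $T$-rung. Equivalently, it is a pair of internally disjoint paths $(s,x,y,t)$ and $(s,x',y',t)$.
* A *ladder* from a $T$-rung $\rho$ to a $T$-rung $\hat\rho$ is a sequence of $4k-1$ rungs of alternating kinds, from $\rho$ to $\hat\rho$, with consecutive rungs linked.
* A *chain at $s$* from an edge $(y^0,t^0)$ to an edge $(y^{2k-1},t^{2k-1})$ consists of edges $y^it^i$ for $0\le i\le 2k-1$ and, for each $1\le i\le 2k-1$, the following: paths $(s,x^i,z^i,t^{i-1})$ and $(s,x^i,w^i,t^i)$, and a ladder from $(y^{i-1},t^{i-1},z^i)$ to $(y^i,t^i,w^i)$.

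The *new vertices* of a ladder are those outside its two end rungs. The new vertices of a chain are those outside $s$ and its two end edges.

**The graph $B$.** Take an $S$-rung $(x,s,x')$ linked to four $T$-rungs $\rho_i=(y_i,t_i,y_i')$, $1\le i\le4$. Add:

* a ladder from $\rho_1$ to $\rho_3$, and a ladder from $\rho_2$ to $\rho_4$;
* a chain at $s$ from $(y_2,t_2)$ to $(y_3,t_3)$, and a chain at $s$ from $(y_3',t_3)$ to $(y_4',t_4)$.

**The graph $D$.** Add to $B$ two adjacent vertices $u,v$. Join $u$ to the centres of all $S$-rungs and $v$ to the centres of all $T$-rungs.

**The graph $F_1$.** Delete from $D$ the five edges $xy_2$, $xy_3$, $xy_4$, $x'y_3'$, $x'y_4'$. Add a vertex $x^*$ adjacent to $s$ and $y_4$.

**The graph $F_2$.** Let $P$ be the subgraph of $D$ induced by $u,v,x,s,x'$ and the ladder from $\rho_1$ to $\rho_3$. It is a cyclic sequence of $4k$ linked rungs together with $u,v$. Let $Q=P-xy_1$, and call $x,y_1$ its *terminals*. Reflecting the cyclic sequence and swapping $u,v$ is an automorphism of $Q$ that exchanges the terminals. Obtain $F_2$ from $C_4$ by replacing each edge with a copy of $Q$ whose terminals are the ends of that edge.

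All these graphs are connected and bipartite. In $B$, $D$, $F_1$ and $Q$, the vertices named $u,x,t$ form one class, and those named $v,s,y,z,w$ form the other.

**Lemma 3.** *The graph $ER_q$ is $F_2$-free for every prime power $q$. It is $F_1$-free when $q$ is even.*

*Proof.* Consider a copy of $Q$ or $F_1$ in $ER_q$. View the vertices in the class of $u$ as points, and replace the others by their polar lines. Edges become incidences. Choose affine coordinates in which $v$ is the line at infinity and $u$ is the vertical direction.

Centres of $S$-rungs are then vertical lines, and centres of $T$-rungs are non-vertical directions. Since the copy is injective, the remaining points are affine and the remaining lines are non-vertical. Let $h$ denote the second coordinate of a point or the intercept of a line. A point $x$ on the vertical line $X=\xi$ lies on a line $y$ of slope $\mu$ exactly when $h(x)=h(y)+\mu\xi$. Hence the *difference* $h(z)-h(z')$ of a rung $(z,c,z')$ is the same for linked rungs, and so is constant along a ladder.

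In $Q$, the rungs $(x,s,x')$ and $\rho_1$ therefore have equal differences. As $x'$ lies on $y_1'$, the point $x$ lies on $y_1$. So the terminals of every copy of $Q$ are adjacent in $ER_q$, and a copy of $F_2$ would give a 4-cycle.

In $F_1$, let $g(y)$ be the height at which the line $y$ meets $s$. A $T$-rung $(y,t,y')$ has difference $g(y)-g(y')$. In a chain, $g(z^i)=h(x^i)=g(w^i)$, so its $i$th ladder gives $g(y^{i-1})=g(y^i)$. Put $a_i=g(y_i)$ and $b_i=g(y_i')$. The two ladders, the two chains and the vertex $x'$ give
$$a_1-b_1=a_3-b_3,\quad a_2-b_2=a_4-b_4,\quad a_2=a_3,\quad b_3=b_4,\quad b_1=b_2 .$$
Thus $a_4=a_1+2(b_3-b_1)$. In characteristic two this forces $x^*=x$, a contradiction. ∎

## 3. Finding ladders and chains

An *$r$-labelled multigraph* is a finite loopless multigraph in which each node $\alpha$ has a set $V(\alpha)$ and each edge $f$ has a set $V(f)$ of size at most $r$. If $f$ joins $\alpha$ and $\beta$, we require $V(\alpha)$ and $V(\beta)$ to be disjoint subsets of $V(f)$. The *interior* of $f$ is $V(f)\setminus(V(\alpha)\cup V(\beta))$.

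A *clean cycle* is a closed walk of length $2k$ whose $2k$ node sets and $2k$ edge interiors are pairwise disjoint. Given a list $L(\alpha)$ for each node, an edge $f$ is *blocked* if $V(f)\setminus V(\alpha)$ meets $L(\alpha)$ for some end $\alpha$ of $f$.

**Lemma 4.** *If an $r$-labelled multigraph with at most $N$ nodes has no clean cycle, then some lists of size at most $\tau=17k^3r^2N^{1/k}$ block every edge.*

*Proof.* Suppose not. We choose an infinite sequence of edges, allowing repetition. At any stage, let $d(\alpha)$ count the chosen edges $f$ at $\alpha$, and let $d(\alpha,z)$ count those with $z\in V(f)\setminus V(\alpha)$. The lists $\{z:d(\alpha,z)>rd(\alpha)/\tau\}$ have size at most $\tau$, and we choose next an edge that they do not block. Then $d(\alpha,z)\le rd(\alpha)/\tau+1$ always holds.

A subsequential limit of the edge frequencies gives weights $w(f)\ge0$ with sum $1$ such that
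$$\sum_{f\ni\alpha:\ z\in V(f)\setminus V(\alpha)}w(f)\le\frac r\tau\,w(\alpha),\qquad\text{where }w(\alpha)=\sum_{f\ni\alpha}w(f).\tag{1}$$
Discard edges and nodes of weight zero. For $f$ joining $\alpha$ and $\beta$, put $\nu(f)=w(f)/\sqrt{w(\alpha)w(\beta)}$, and extend $\nu$ multiplicatively to walks. Let $M$ be the $\nu$-weighted adjacency matrix and let $h_j=\operatorname{tr}M^j$. The symmetric matrix $M$ fixes the vector $(\sqrt{w(\alpha)})_\alpha$, so $h_{2k}\ge1$. By Hölder's inequality,
$$h_{2k-2}\le N^{1/k}h_{2k}^{1-1/k}\le N^{1/k}h_{2k}.$$

Every closed $2k$-walk has two overlapping sets. After a rotation and possibly a reflection, it therefore begins with an edge $f$ from $\alpha$ to $\beta$, followed by a $k$-walk $\omega$ from $\beta$ to some node $\zeta$, such that $V(f)\setminus V(\beta)$ meets the set of an edge of $\omega$. Summing over these pairs $(f,\omega)$ gives $h_{2k}\le4kZ$, where
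$$Z=\sum_{(f,\omega)}\nu(f)\nu(\omega)M^{k-1}(\zeta,\alpha).$$
By Cauchy–Schwarz,
$$Z^2\le\Bigg(\sum_{(f,\omega)}\frac{w(f)}{w(\beta)}\nu(\omega)M^k(\beta,\zeta)\Bigg)\Bigg(\sum_{(f,\omega)}\frac{w(f)}{w(\alpha)}\,\frac{\nu(\omega)}{M^k(\beta,\zeta)}M^{k-1}(\zeta,\alpha)^2\Bigg).$$
Summing first over $f$ and using (1), the first factor is at most $(kr^2/\tau)h_{2k}$. Summing first over $\omega$ and then over $f$, the second is at most $h_{2k-2}$. Hence $\tau\le16k^3r^2N^{1/k}$, a contradiction. ∎

A random vertex $z$ is *unpredictable from* a random variable $X$ if $\mathbb P(z\in L(X))=o(1)$, uniformly over all list functions with $|L(X)|\le n^\delta$. This property survives conditioning on an event that holds whp. We also use the following observation.

> **(U)** If $z$ is unpredictable from $X$, and $Y$ is conditionally independent of $z$ given $X$, then $z$ is unpredictable from any function of $(X,Y)$.

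To see this, fix the worst value of $Y$ for each value of $X$.

A random step is *spread* if:

* **(S1)** each of $y,t,y'$ is unpredictable from $(x,s,x')$;
* **(S2)** each of $x,s,x'$ is unpredictable from $(y,t,y')$;
* **(S3)** each of $x',y'$ is unpredictable from $(s,x,y,t)$, and each of $x,y$ is unpredictable from $(s,x',y',t)$.

When sets $S,T$ of host vertices are specified, we require $S$-rungs to have centres in $S$ and $T$-rungs to have centres in $T$.

**Lemma 5.** *Let $G$ have at most $n$ vertices, let $S,T\subseteq V(G)$, and fix $R$. Take two copies of a spread random step that share their $S$-rung $(x,s,x')$ and are conditionally independent given it. Let $\rho_i=(y_i,t_i,y_i')$, $i=1,2$, be their $T$-rungs.*

*Then whp $\rho_1$ and $\rho_2$ are disjoint, and for every set $Z$ of at most $R$ vertices each of the following exists with its new vertices outside $Z$:*

* *a ladder from $\rho_1$ to $\rho_2$;*
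* *a chain at $s$ from $(y_1,t_1)$ to $(y_2,t_2)$;*
* *a chain at $s$ from $(y_1',t_1)$ to $(y_2',t_2)$.*

*Consequently, for large $n$, the graph $G$ contains a copy of $B$ whose four initial steps lie in the support of the random step.*

*Proof.* Call an edge $f$ of a labelled multigraph *$R$-rich* if, for every set $Z$ of size at most $R$ disjoint from $V(f)$, some clean cycle through $f$ avoids $Z$.

*Claim.* Consider a 9-labelled multigraph with at most $n^4$ nodes. Suppose that a random edge is blocked with probability $o(1)$ by any lists of size at most $n^\delta$. Then for each fixed $R$ it is $R$-rich whp.

For each edge $f$ that is not rich, choose a witness $Z_f$. Let $U$ contain each label independently with probability $1/2$. Keep those non-rich $f$ with $V(f)\subseteq U$ and $Z_f\cap U=\emptyset$. For some $U$, the kept edges carry at least a $2^{-9-R}$ fraction of the probability of the non-rich edges. They contain no clean cycle, since it would avoid the witnesses of its own edges. By Lemma 4 they are all blocked by lists of size $O(n^{4/k})\le n^\delta$. So they have probability $o(1)$, which proves the claim.

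A *wedge* is a pair of steps with the same $S$-rung and disjoint $T$-rungs. By (S1) and (U), each vertex of either $T$-rung is unpredictable from the other step. In particular, our two steps form a wedge whp.

First take the $T$-rungs as nodes and the wedges as edges, each labelled by its vertex set. By (S2) and the previous paragraph, the claim applies. So whp our wedge is $R'$-rich, where $R'=R+|V(B)|$. Removing a wedge from a clean cycle leaves a ladder between its $T$-rungs. The new vertices of this ladder avoid the wedge automatically, so they can be made to avoid any given $R'$ vertices.

Next take the 3-paths $(s,x,y,t)$ as nodes, with labels $\{y,t\}$. Each wedge that was $R'$-rich in the first multigraph gives an edge from $(s,x,y_1,t_1)$ to $(s,x,y_2,t_2)$, labelled by its seven vertices other than $s,x$. By (S1), (S3) and (U), the claim applies again, so whp our wedge is $R$-rich here.

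All nodes of a clean cycle in this second multigraph share $s$ and $x$. The other $2k-1$ wedges of such a cycle supply the vertices $y^i,t^i,x^i,z^i,w^i$ of a chain, with the new ones outside $Z$. Each of these wedges is $R'$-rich in the first multigraph, so we can add the ladders one at a time, avoiding $Z$ and all earlier vertices. This gives the first chain. The second follows by exchanging primed and unprimed vertices.

For the last assertion, take four conditionally independent steps and $R=|V(B)|$. Add the two ladders and two chains one at a time. ∎

## 4. The Turán number of $D$

**Lemma 6.** *Let $G$ have at most $n$ vertices and maximum degree at most $\Delta$, and let $|S|,|T|\le m$. Let $\mathcal W$ be a nonempty family of 3-paths $(s,x,y,t)$ with $s\in S$ and $t\in T$. Suppose that in each of them the pairs $\{s,y\}$ and $\{x,t\}$ have codegree at most $\lambda$, and $|N(x)\cap S|,|N(y)\cap T|\le\kappa$. If*
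$$|\mathcal W|^2\ge n^{5\delta}m^3\Delta^2(\lambda^2+\kappa)\qquad\text{and}\qquad|\mathcal W|\ge n^{3\delta}m^2\lambda,\tag{2}$$
*then there is a spread random step with both of its paths in $\mathcal W$.*

*Proof.* Call a path *$y$-flexible* if at least $n^{2\delta}$ paths of $\mathcal W$ share its $s,x,t$. Define *$x$-flexible* symmetrically. These properties split $\mathcal W$ into four types. Let $\mathcal W'$ be the largest.

Choose $(s,x,y,t)$ uniformly from $\mathcal W'$, and then choose $(s,x',y',t)$ uniformly among the paths of $\mathcal W'$ with the same ends. The two paths are exchangeable. Whp at least $w_0=n^{-\delta}|\mathcal W|/m^2$ paths of $\mathcal W'$ have the chosen ends. Each outcome with this property has probability at most $4/(|\mathcal W|w_0)$. By (2),
$$\text{any set of at most }n^{3\delta}m\Delta^2(\lambda^2+\kappa)\text{ outcomes has probability }o(1).\tag{3}$$

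Given the first path, at most $n^\delta\lambda=o(w_0)$ choices of the second have $x'$ in a prescribed list. The same holds for $y'$. This proves (S3), and shows that the two paths form a step whp.

For (S1), note that there are at most $m\Delta^2$ triples $(x,s,x')$. At most $m\Delta^2n^\delta\lambda^2$ outcomes have $t\in L(x,s,x')$, so $t$ is unpredictable by (3). For $y$ there are two cases.

* If the paths of $\mathcal W'$ are not $y$-flexible, choose $y,t,y'$ in turn. At most $m\Delta^2\cdot n^\delta\cdot\kappa\cdot n^{2\delta}$ outcomes have $y\in L(x,s,x')$, so (3) applies.
* If they are $y$-flexible, at most $n^{-2\delta}|\mathcal W|$ triples $(s,x,t)$ occur. So $y$ is unpredictable from $(s,x,t)$, and hence from $(x,s,x')$ by (U).

The vertex $y'$ and condition (S2) follow by symmetry. Finally, condition on the two paths forming a step. ∎

Suppose that $G$ has $n$ vertices and maximum degree at most $\Delta$, and that every edge lies in at most $\Lambda$ four-cycles. For an edge $ab$ we have $\sum_{c\in N(b)\setminus\{a\}}(\operatorname{codeg}(a,c)-1)\le\Lambda$. So for $\theta\ge2$,
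$$\text{at most }2n\Delta\Lambda/\theta\text{ two-paths have ends of codegree greater than }\theta.\tag{4}$$

**Lemma 7.** $\mathrm{ex}(n,B)\le n^{7/5+o(1)}$.

*Proof.* Let $1+a=\limsup\log\mathrm{ex}(n,B)/\log n$, so $a<1$. Suppose $a>2/5$. Then $a(3-a)>1.04$, so we can choose $0<b<a<c<1$ with $b(3-c)>1.04$.

By regularisation there are $B$-free graphs $G$ with all degrees $\Theta(d)$, where $d=n^b$. The neighbourhoods of the two ends of an edge together have $O(d)$ vertices, and so span $o(d^{1+c})$ edges. Thus $\Lambda=o(d^{1+c})$.

Put $\lambda=d^c$. By (4), there are $\Theta(nd^3)$ three-paths satisfying the codegree condition of Lemma 6. Take $S=T=V(G)$, $m=n$ and $\kappa=\Delta=O(d)$. Since $\lambda^2+\kappa=O(d\lambda)$, both inequalities in (2) follow from $d^3/\lambda\ge n^{1.04}$. Lemmas 6 and 5 give a copy of $B$, a contradiction. ∎

**Lemma 8.** *Fix $\varepsilon\in[\delta,1/500]$ and let $n$ be large. Let $G$ be an $n$-vertex graph of maximum degree at most $\Delta=n^{1/2+\varepsilon}$ in which every edge lies in at most $n^{3/4-20\varepsilon}$ four-cycles. For every family $\mathcal W$ of at least $n^{5/2-\varepsilon}$ three-paths, $G$ contains a copy of $D$ with $(s,x,y_4,t_4)\in\mathcal W$.*

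*Proof.* Put $\lambda=n^{1/4-16\varepsilon}$ and $\kappa=n^{1/2-30\varepsilon}$. By (4), only $O(n^{5/2-2\varepsilon})$ three-paths contain a 2-path whose ends have codegree above $\lambda$. Remove them from $\mathcal W$.

By Cauchy–Schwarz there are $\Omega(n^{3-2\varepsilon})$ pairs $(s,x,y,t),(s,u,v,t)\in\mathcal W$ with the same ends. Only $O(n\Delta^3\lambda)=O(n^{11/4})$ of these pairs share an inner vertex. Discard them.

Next count the pairs with $\operatorname{codeg}(x,u)>\kappa$. By (4) there are $O(n^{7/4+11\varepsilon})$ choices for $(x,s,u)$. There are then at most $\Delta^2$ choices for $y,t$ and at most $\lambda$ for $v$. The total is $O(n^{3-3\varepsilon})$. The same bound holds for pairs with $\operatorname{codeg}(y,v)>\kappa$. Discard both kinds.

Some ordered edge $(u,v)$ occurs in $\Omega(n^{3/2-3\varepsilon})$ of the remaining pairs. Apply Lemma 6 to the corresponding paths $(s,x,y,t)$ in $G-u-v$, with $S=N(u)\setminus\{v\}$, $T=N(v)\setminus\{u\}$ and $m=\Delta$. The right sides in (2) are $O(n^{3-20\varepsilon})$ and $O(n^{5/4})$, so (2) holds. Lemma 5 gives a copy of $B$, and $u,v$ extend it to the required copy of $D$. ∎

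To check the 4-cycle hypothesis, suppose that an edge $ab$ lies in $\Lambda$ four-cycles. A random split of the vertices gives disjoint sets $A\subseteq N(a)\setminus\{b\}$ and $A'\subseteq N(b)\setminus\{a\}$ with at least $\Lambda/4$ edges between them. A copy of $B$ in this bipartite graph extends to $D$ by adding $a$ and $b$. A copy of $D$ in it yields $F_1$, with $a$ or $b$ as $x^*$. So in graphs of maximum degree at most $\Delta$,
$$\Lambda\le4\,\mathrm{ex}(2\Delta,B)\ \text{ if $G$ is $D$-free},\qquad\Lambda\le4\,\mathrm{ex}(2\Delta,D)\ \text{ if $G$ is $F_1$-free}.\tag{5}$$

**Proposition 9.** $\mathrm{ex}(n,D)=O(n^{3/2-\gamma})$.

*Proof.* Otherwise regularisation gives $D$-free graphs with all degrees $\Theta(n^{1/2-\gamma})$. By (5) and Lemma 7, every edge lies in at most $n^{0.71}$ four-cycles. There are $\Theta(n^{5/2-3\gamma})$ three-paths, and $3\gamma<1/500$. This contradicts Lemma 8 with $\varepsilon=1/500$. ∎

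## 5. Proof of Theorem 2

Identify graphs on $[n]$ with their edge sets, and put $R=|V(F_2)|$. For a graph $H$, let $\mathrm{cl}(H)$ consist of the pairs $ab$ with the following property: for every set $Z$ of at most $R$ other vertices, $H-Z$ contains a copy of $Q$ with terminals $a,b$. This closure has three properties.

**(a)** *If $H$ is $F_2$-free, then $\mathrm{cl}(H)$ is $C_4$-free.* Otherwise we could choose the four copies of $Q$ one at a time.

**(b)** *$|H\setminus\mathrm{cl}(H)|=O(n^{3/2-\gamma})$.* Choose a witness $Z_e$ for each $e\in H\setminus\mathrm{cl}(H)$. Take a uniformly random vertex set $U$, and keep the edges $e\subseteq U$ with $Z_e\cap U=\emptyset$. The kept graph is $P$-free, since a copy of $P$ would contain a copy of $Q$ avoiding the witness of its edge $xy_1$. Hence $|H\setminus\mathrm{cl}(H)|\le2^{R+2}\mathrm{ex}(n,P)$. Now use $P\subseteq D$ and Proposition 9.

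**(c)** *Whether $e\in\mathrm{cl}(H)$ does not depend on whether $e\in H$.* This holds because the terminals of $Q$ are not adjacent.

By (a) and (b), $\mathrm{ex}(n,F_2)\le\mathrm{ex}(n,C_4)+O(n^{3/2-\gamma})$. Lemma 3, with a prime $q=(1-o(1))\sqrt n$, gives the matching lower bound. This proves part 1.

Now let $G$ be $F_2$-free. Let $H\subseteq G$ contain each edge independently with probability $\theta=n^{-\gamma/2}$. By (c) and (b),
$$\theta\,\mathbb E|G\setminus\mathrm{cl}(H)|=\mathbb E|H\setminus\mathrm{cl}(H)|=O(n^{3/2-\gamma}).$$
So for some $H$, both $H$ and $G\setminus\mathrm{cl}(H)$ have $O(n^{3/2-\gamma/2})$ edges. These two graphs determine
$$\Gamma=\mathrm{cl}(H)\cup(G\setminus\mathrm{cl}(H))\supseteq G,$$
and $|\Gamma|\le(\frac12+o(1))n^{3/2}$ by (a). Thus every $F_2$-free graph lies in one of $\exp(O(n^{3/2-1/4000}\log n))$ graphs $\Gamma$ of this size.

By Chernoff's bound, a fixed $\Gamma$ shares more than $(\frac12+o(1))pn^{3/2}$ edges with $G_{n,p}$ with probability at most $\exp(-\Omega(pn^{3/2}/\log^2n))$, for a suitable $o(1)$ term. For $p\ge n^{-1/5000}$, a union bound gives the upper bound in part 2. Intersecting $G_{n,p}$ with a fixed extremal graph gives the lower bound.

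Finally take $p=n^{-1/5000}$. Whp $G_{n,p}$ contains $(\frac12-o(1))pn$ edge-disjoint Hamilton cycles [14]. Their union $H$ is $\Delta$-regular with $\Delta\sim n^{4999/5000}$. By part 2, for large $n$,
$$\frac{\mathrm{ex}(H,F_2)}{e(H)}\le(1+o(1))n^{-1/2}\le\Delta^{-1/2-1/10000}.$$
This proves part 3. ∎

## 6. The upper bound for $F_1$

Call a walk $(a,b,c)$ *simple* if $a\ne c$ and $b$ is the only common neighbour of $a$ and $c$.

**Lemma 10.** *An $F_1$-free $n$-vertex graph of maximum degree at most $\sqrt n\log n$ has $o(n^2)$ non-simple 2-walks. Consequently $\sum_w\deg(w)^2\le(1+o(1))n^2$.*

*Proof.* There are $o(n^2)$ closed 2-walks. Suppose that, along a subsequence, there are $\Omega(n^2)$ non-simple 2-paths $(s,x,y)$. At most $n^2/\log n$ of them have $\deg(y)<\sqrt n/\log^2n$. For each of the others, fix a common neighbour $x^*\ne x$ of $s$ and $y$, and extend the path in all ways to a 3-path $(s,x,y,t)$ with $t\ne x^*$. This gives $n^{5/2-o(1)}$ paths.

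By a random choice, there is a vertex set $U$ such that at least $1/32$ of these paths lie in $U$ and have $x^*\notin U$. By (5) and Proposition 9, every edge lies in at most $n^{3/4-1/4000+o(1)}\le n^{3/4-20\delta}$ four-cycles. Apply Lemma 8 with $\varepsilon=\delta$ to these paths, in the graph formed by the edges inside $U$. We obtain a copy of $D$ in $U$ for which $s$ and $y_4$ have a common neighbour outside $U$. This gives $F_1$, a contradiction.

The last assertion follows because there are at most $n^2$ simple 2-walks. ∎

**Proposition 11.** *We have $\mathrm{ex}(n,F_1)\le(\frac12+o(1))n^{3/2}$. If equality holds along a sequence, put $q=\lfloor\sqrt n\rfloor$. Then along that sequence there are $F_1$-free $n$-vertex graphs with maximum degree at most $q$, with $(\frac12-o(1))q^3$ edges, and with $o(q^4)$ non-simple 2-walks.*

*Proof.* Lemma 10 excludes $F_1$-free graphs with all degrees in $[2\sqrt n,K\sqrt n]$. By regularisation, $\mathrm{ex}(n,F_1)=O(n^{3/2})$.

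In an extremal graph, the set $A$ of vertices of degree above $\sqrt n\log n$ therefore has size $O(n/\log n)$. Cover the vertex set by $O(\log n)$ sets of size at most $n/\log n$, and apply the bound just proved to the union of $A$ with each of them. This shows that $O(n^{3/2}/\sqrt{\log n})$ edges meet $A$. Delete these edges. Lemma 10 and Cauchy–Schwarz now give the upper bound.

In the case of equality, $\sum_w\deg(w)=(1+o(1))n^{3/2}$. With Lemma 10 this gives $\sum_w(\deg(w)-q)^2=o(n^2)$, so $\sum_w|\deg(w)-q|=o(n^{3/2})$. Deleting $o(n^{3/2})$ further edges makes the maximum degree at most $q$. ∎

## 7. Nearly extremal graphs

For permutations $g,h$ of $[q]$, let $d(g,h)$ be the proportion of points on which they differ. This metric is invariant under left and right multiplication.

**Lemma 12.** *Let $0<\varepsilon<10^{-3}$, and let $\Sigma$ be a nonempty set of permutations with pairwise distances at least $1/2$. Let $\Sigma_0\subseteq\Sigma$ have size at least $(1-\varepsilon)|\Sigma|$. Suppose that every $\sigma\in\Sigma_0$ satisfies $d(\sigma^2,\mathrm{id})\le\varepsilon$, and satisfies $d(\sigma\tau,\Sigma)\le\varepsilon$ for at least $(1-\varepsilon)|\Sigma|$ elements $\tau\in\Sigma$. Then some power of two lies between $(1-\varepsilon)|\Sigma|$ and $|\Sigma|/(1-2\varepsilon)$.*

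*Proof.* For $\sigma\in\Sigma_0$, sending $\tau$ to the element of $\Sigma$ within $\varepsilon$ of $\sigma\tau$ is a partial injection of $\Sigma$. Composing these injections shows the following. If $g$ is a product of $j$ elements of $\Sigma_0$, then
$$d(g\tau,\Sigma)\le j\varepsilon\quad\text{for at least }(1-j\varepsilon)|\Sigma|\text{ elements }\tau\in\Sigma,\tag{6}$$
and distinct $\tau$ give distinct nearby elements of $\Sigma$.

Let $\mathcal H_0=\Sigma_0\Sigma_0$. For $g,h\in\mathcal H_0$, choose $\tau$ satisfying (6) for both. This shows that either $d(g,h)\le4\varepsilon$ or $d(g,h)\ge\frac12-4\varepsilon$. So being at distance below $1/4$ is an equivalence relation on $\mathcal H_0$, and its classes have diameter at most $4\varepsilon$. Let $\mathcal H$ be the set of classes.

By (6) with $j=4$, there are $\sigma,\tau\in\Sigma_0$ with $d(gh\tau,\sigma)\le4\varepsilon$, and hence $d(gh,\sigma\tau)\le5\varepsilon$. Define $[g][h]=[\sigma\tau]$. The gap between classes makes this product well defined and associative. The class of $\sigma^2$ is an identity, and $[\tau\sigma]$ is inverse to $[\sigma\tau]$. Thus $\mathcal H$ is a group.

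Fixing one factor shows that $|\mathcal H|\ge|\Sigma_0|$. By (6), a representative $g$ of each class gives at least $(1-2\varepsilon)|\Sigma|$ pairs $(\tau,\sigma)\in\Sigma^2$ with $d(g\tau,\sigma)\le2\varepsilon$. Different classes give disjoint sets of pairs. Hence $|\mathcal H|\le|\Sigma|/(1-2\varepsilon)$.

Fix $\sigma\in\Sigma_0$. For at least $(1-3\varepsilon)|\Sigma|$ elements $\tau\in\Sigma_0$, the product $\sigma\tau$ is within $\varepsilon$ of $\Sigma_0$, so $[\sigma\tau]^2=1$. Therefore more than $3/4$ of the elements $h\in\mathcal H$ satisfy $h^2=1$. For any such $h$, more than half of all $g$ satisfy $g^2=(gh)^2=1$ and hence commute with $h$. So $h$ is central. These elements $h$ therefore form a subgroup, which must be all of $\mathcal H$. Thus $|\mathcal H|$ is a power of two. ∎

**Proposition 13.** *If $\mathrm{ex}(n,F_1)=(\frac12+o(1))n^{3/2}$ along a sequence, then $\sqrt n=(1+o(1))2^m$ along it, for some integers $m=m(n)$.*

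*Proof.* Let $G$ and $q$ be given by Proposition 11. Call a random tuple *near-uniform* if its distribution is within $o(1)$ of uniform in total variation.

**Step 1: coordinates.** Number the edges at each vertex $w$ by distinct elements of $[q]$. Write $w\cdot i$ for the neighbour numbered $i$, if it exists.

Start at a uniform vertex and follow three independent uniform numbers. At each time, each vertex has probability at most $1/n$, and each 2-walk has probability at most $1/(nq^2)$. So whp the walk exists and both of its 2-subwalks are simple. An end of a uniform edge takes each value with probability at most $(1+o(1))/n$. We can therefore fix an edge $uv$ such that the same conclusion holds for walks starting at $u$ and for walks starting at $v$.

Put $S=N(u)$, $T=N(v)$ and
$$s_i=u\cdot i,\qquad x(i,a)=s_i\cdot a,\qquad t_j=v\cdot j,\qquad y(j,b)=t_j\cdot b .$$
We call $i,j$ *letters* and $a,b$ *heights*. The label $(i,a)$ is *proper* if $(u,s_i,x(i,a))$ is simple and avoids $v$. Define proper labels $(j,b)$ symmetrically. Each of the maps $x,y$ is injective on its proper labels and covers all but $o(n)$ vertices.

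Call $(i,a,j,b)$ *genuine* if both labels are proper and $(s_i,x(i,a),y(j,b),t_j)$ is a walk whose two 2-subwalks are simple. By the degree bound and the choice of $uv$, there are $(1-o(1))q^3$ genuine quadruples. For fixed $i,j$, simplicity implies that the genuine pairs $(a,b)$ form a matching. Extend it to a permutation $\pi_{ij}$ of $[q]$. For independent uniform $i,a,j,i'$ we have:

* **(G1)** whp $(i,a,j,\pi_{ij}a)$ is genuine;
* **(G2)** $(i,a,i',a')$ is near-uniform, where $a'=\pi_{i'j}^{-1}\pi_{ij}a$.

The first is immediate. For the second, by (G1) the tuple $(i,a,j,i')$ gives whp a 2-walk $(x(i,a),y(j,\pi_{ij}a),x(i',a'))$ with proper labels. This walk determines the tuple, so it is simple whp. In that case its ends determine $j$. Thus $(i,a,j,i')\mapsto(i,a,i',a')$ is injective on a $1-o(1)$ fraction of $[q]^4$, which proves (G2).

Say that $s_i$ and the vertices $x(i,a)$ with proper labels *belong to* the letter $i$, and similarly for $j$. A vertex belongs to at most two values of $i$ and at most two values of $j$. Hence:

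* **(G3)** if a letter is uniform and independent of a random vertex, up to $o(1)$ in total variation, then whp the vertex does not belong to that letter.

**Step 2: chains.** For uniform $(i,a,b,j)$, consider the rungs
$$(x(i,a),s_i,x(i,b))\qquad\text{and}\qquad(y(j,\pi_{ij}a),t_j,y(j,\pi_{ij}b)).$$
By (G1) and (G3), whp both quadruples are genuine and the rungs form a step. Condition on this event.

The resulting step is spread. Indeed, each of $y,t,y'$ determines $j$, which before conditioning is uniform given $(i,a,b)$. Since $n^\delta=o(q)$, this gives (S1), and (S2) is symmetric. For (S3), either primed vertex determines $b$ once $i,j$ are known, and either unprimed vertex $x,y$ determines $a$.

In Lemma 5, each tuple $(i,a,b,j,j')$ giving two such steps has probability at least $q^{-5}$. So that lemma, with $R=|V(F_1)|$, gives:

* **(G4)** for all but $o(q^4)$ tuples $(i,a,j,j')$, there is a chain at $s_i$ from $(y(j,\pi_{ij}a),t_j)$ to $(y(j',\pi_{ij'}a),t_{j'})$ whose new vertices avoid any prescribed $R$ vertices.

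**Step 3: words.** A *word* is a sequence of letters $W=(i_0,j_1,i_1,\dots,i_{2k-1},j_{2k})$. Its *base* is $i_0$, and we set $i_{2k}=i_0$. We also write $W$ for the permutation obtained by applying
$$\pi_{i_rj_r}^{-1}\pi_{i_{r-1}j_r}\qquad(r=1,\dots,2k)$$
in this order. *Tracing* a height $a$ along $W$ gives the vertices
$$x(i_0,a),\ \ y(j_1,\pi_{i_0j_1}a),\ \ \dots,\ \ x(i_0,W(a)).$$

If $W$ and $a$ are independent and uniform, then each height in the trace is uniform and independent of $W$. By (G1), whp all quadruples along the trace are genuine. Applying (G2) at position $r$, with the other letters fixed, gives:

* **(G5)** for each $r$, the tuple consisting of $a$, $W(a)$ and all letters except $j_r$ is near-uniform.

**Step 4: using that $G$ is $F_1$-free.** Choose $W,a,b$ independently and uniformly. Choose $W'=(i_0,j_1',\dots,j_{2k}')$ uniformly among the words with the same base that satisfy $W'(b)=W(b)$. We claim that
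$$W'W(a)=a\quad\text{whp}.\tag{7}$$

The height $W(a)$ is uniform and independent of $(W,W',b)$. So both $X=(W,a,b)$ and $X'=(W',W(a),b)$ are uniform. Given either triple, the other word is uniform subject to its base and its value at $b$. By (G5), each non-base letter of either word is therefore uniform and independent of the other triple, up to $o(1)$.

Trace the pair $(a,b)$ along $W$. The rungs at the non-base letters are our candidate ladder from $\rho_1$ to $\rho_3$. Trace $(W(a),b)$ along $W'$ to get a candidate ladder from $\rho_2$ to $\rho_4$. Set
$$s=s_{i_0},\qquad x=x(i_0,a),\qquad x'=x(i_0,b),\qquad x^*=x(i_0,W'W(a)).$$
Whp all labels are proper and all edges of $F_1$ outside its two chains are present. We check that whp these vertices are distinct, except possibly for $x$ and $x^*$.

* They avoid $u$ and $v$, because the labels are proper.
* Consider two vertices at different letter positions, counting the common base as one position. One of the positions is not the base. Its letter is uniform and independent of the other vertex, up to $o(1)$, so (G3) applies.
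* Two vertices at the same position, other than $x$ and $x^*$, are distinct as soon as $b\notin\{a,W(a),W'W(a)\}$. This holds whp.

Since $W'(b)=W(b)$, the two chains of $F_1$ correspond in (G4) to the tuples
$$(i_0,W(a),j_1',j_{2k})\qquad\text{and}\qquad(i_0,W(b),j_{2k},j_{2k}').$$
Both are near-uniform. So whp the two chains can be added one at a time, avoiding all earlier vertices. As $G$ is $F_1$-free, whp $x^*=x$. This proves (7).

**Step 5: the group.** By (7), $\mathbb E\,d(W'W,\mathrm{id})=o(1)$. The words $W,W'$ are conditionally independent and identically distributed given $(i_0,b,W(b))$. Taking a third such copy $W''$, we have
$$d(W,W')\le d(W''W,\mathrm{id})+d(W''W',\mathrm{id}).$$
It follows that
$$\mathbb E\,d(W,W')=o(1)\qquad\text{and}\qquad\mathbb E\,d(W^2,\mathrm{id})=o(1).\tag{8}$$

Next take three uniform half-words $(i_0,j_1,\dots,j_k,i_k)$ that share $i_0$ and $i_k$ and are otherwise independent. Let $U_1,U_2,U_3$ be their permutations. For $r\ne r'$, the permutation $W_{rr'}=U_r^{-1}U_{r'}$ is that of a uniform word with base $i_0$, and
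$$W_{12}^{-1}W_{13}=W_{23}.\tag{9}$$
Given $b$ and the first half-word, $W_{12}(b)$ and $W_{13}(b)$ are independent. So (G5) shows that $(i_0,b,W_{12}(b),W_{13}(b))$ is near-uniform.

By averaging, we can fix $i_0$ and $b$ so that (8) still holds, and so that both $(W_{12}(b),W_{13}(b))$ and $(a,W(a))$ are near-uniform on $[q]^2$. In particular, $W(b)$ is near-uniform. By (8) there are permutations $\sigma_c$, $c\in[q]$, with
$$\mathbb E\,d(W,\sigma_{W(b)})=o(1).\tag{10}$$

It follows that $(a,\sigma_c(a))$ is near-uniform for independent uniform $a,c$. So under the map $(a,c)\mapsto(a,\sigma_c(a))$ from $[q]^2$ to itself, all but $o(q^2)$ pairs are alone in their fibre. Keep those $c$ for which this holds for at least half of all $a$. The corresponding permutations form a set $\Sigma$ of size $(1-o(1))q$ with pairwise distances at least $1/2$.

For independent uniform $\sigma,\tau\in\Sigma$, (8) and (10) give $\mathbb E\,d(\sigma^2,\mathrm{id})=o(1)$. Likewise, (9) and (10) give $\mathbb E\,d(\sigma^{-1}\tau,\Sigma)=o(1)$. Hence $\mathbb E\,d(\sigma\tau,\Sigma)=o(1)$. By Markov's inequality, Lemma 12 applies with some $\varepsilon=o(1)$. So $q$ is $1+o(1)$ times a power of two. ∎

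**Proof of Theorem 1.** By Lemma 3, $ER_{2^m}$ is $F_1$-free for every $m$. Adding isolated vertices gives $\mathrm{ex}(n,F_1)=\Omega(n^{3/2})$ for all $n$. If $n=(1+o(1))4^m$, then adding or deleting $o(n)$ vertices gives $\mathrm{ex}(n,F_1)\ge(\frac12-o(1))n^{3/2}$.

Proposition 11 gives the upper bound $(\frac12+o(1))n^{3/2}$ for all $n$. Proposition 13 shows that it is attained only along sequences with $n=(1+o(1))4^m$. In particular, the upper limit of $\mathrm{ex}(n,F_1)/n^{3/2}$ along $n=2\cdot4^m$ is strictly less than $1/2$. ∎
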